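\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\uy}{\mathbf{y}}
\newcommand{\uz}{\mathbf{z}}
\newcommand{\ur}{\mathbf{r}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\baselineskip=17pt

\title[Approximation to non-real numbers]
{Optimal approximation to non-real numbers by algebraic integers of
degree five and seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle


\section{Introduction}


The {\it height} $H(P)$ of a polynomial $P$ is the maximum modulus
of its coefficients, and the height $H(\alpha)$ of an algebraic
number $\alpha$ is that of its minimal polynomial over $\bZ$. Given
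a transcendental number $\xi$ and an integer $d\ge2$, Davenport and
Schmidt studied in \cite{DS2} the exponents $\tau$ for which
$$
 |\xi-\alpha|\le cH(\alpha)^{-\tau}
$$
has infinitely many solutions in algebraic integers $\alpha$ of
degree at most $d$. A count of volumes suggests $\tau=d$ when $\xi$
is real, and $\tau=d/2$ when it is not. The best exponent valid for
all real $\xi$ is indeed $2$ for $d=2$. For $d=3$ it is $\gamma^2$,
where $\gamma=(1+\sqrt5)/2$: this value was reached in \cite{DS2},
and Roy proved in \cite{Roy2} that it cannot be improved. In larger
degree only estimates are available (see \cite{PR}).

For non-real numbers, Bugeaud and Evertse \cite{BE} studied the case
where $\xi$ is algebraic, by means of the subspace theorem. As far
as we know, the best exponent for transcendental numbers, real or
not, has not been determined in any degree $d\ge4$. Our main result
determines it for non-real numbers in degrees $5$ and $7$.

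\begin{theorem}\label{thm:integers}
Let $(d,\tau)$ be either $(5,2)$ or $(7,\gamma^2)$, and let
$\xi\in\bC\setminus\bR$ with $[\bQ(\xi):\bQ]\ge d-1$. There is a
constant $c>0$ such that
$$
 0<|\xi-\alpha|\le cH(\alpha)^{-\tau}
$$
for infinitely many algebraic integers $\alpha$ of degree $d$.

In both cases the exponent is optimal: with any larger value of
$\tau$ the conclusion fails for some transcendental
$\xi\in\bC\setminus\bR$, even if all algebraic integers of degree at
most $d$ are allowed.
\end{theorem}

We will see that, in fact, only the constant $c$ can be improved. In
particular, there is a transcendental non-real $\xi$ for which
$H(\alpha)^{\gamma^2}|\xi-\alpha|$ stays away from $0$ as $\alpha$
runs through the algebraic integers of degree at most $7$.

By the duality argument of \cite{DS2}, Theorem \ref{thm:integers}
reduces to a criterion of algebraicity. For $m\ge1$, the points
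$$
 \uz(a)=\big(\re(a),\re(a\xi),\dots,\re(a\xi^m)\big),
 \qquad a\in\bC,
$$
form a plane $E_m$ of $\bR^{m+1}$. For $\ux\in\bR^{m+1}$, let
$\|\ux\|$ be its Euclidean norm and let $L(\ux)$ be its distance to
$E_m$.

\begin{theorem}\label{thm:points}
Let $(n,\lambda)$ be either $(4,1)$ or $(6,1/\gamma)$, and let
$\xi\in\bC\setminus\bR$ with $[\bQ(\xi):\bQ]\ge n$. There are a
constant $c>0$ and arbitrarily large values of $X$ for which
\begin{equation}\label{sys:points}
 \|\ux\|\le X,\qquad L(\ux)\le cX^{-\lambda}
\end{equation}
has no non-zero solution $\ux\in\bZ^{n+1}$.
\end{theorem}

The corresponding statement for polynomials is Gel'fond's criterion.
Arbour and Roy \cite{AR} showed that its optimal exponent in degree
two is $\gamma^2$. For non-real numbers we obtain the optimal
exponent in degree four, where the box principle only gives $3/2$.

\begin{theorem}\label{thm:four}
Let $\xi\in\bC\setminus\bR$ with $[\bQ(\xi):\bQ]>4$. There are a
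constant $c>0$ and arbitrarily large values of $X$ such that every
non-zero $P\in\bZ[T]$ of degree at most $4$ and height at most $X$
satisfies $|P(\xi)|>cX^{-\gamma^2}$. For some transcendental
$\xi\in\bC\setminus\bR$, this is false when $c$ is large.
\end{theorem}

Our arguments do not give the optimal exponent $\tau_n$ of
Gel'fond's criterion for real numbers in any degree $n\ge3$. They do
however lower the bound $\tau_3\le2+\sqrt5\cong4.236$ of Po\"els
\cite{Poe} in the first case left open by \cite{AR}.

\begin{theorem}\label{thm:three}
Let $\xi\in\bR$ and let $w>7-2\sqrt2\cong4.172$. Suppose that, for
each large $X$, some non-zero $P\in\bZ[T]$ of degree at most $3$ and
height at most $X$ satisfies $|P(\xi)|\le X^{-w}$. Then
$[\bQ(\xi):\bQ]\le3$.
\end{theorem}

The proof of Theorem \ref{thm:points}, in Section 3, takes Theorem
1a of \cite{DS2} as its model and works with blocks of consecutive
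coordinates as in \cite{DS2} and \cite{PR}. The difficulty is that
the natural analogues of the two determinants of Davenport and
Schmidt may vanish. We show that the inequalities which they would
provide hold nevertheless. Theorem \ref{thm:integers} is deduced in
Section 4. The last two theorems are proved in Sections 5 and 6.
They use generalized resultants of three polynomials, as in
\cite{Poe}, together with the relations of degree one among these
polynomials.


\section{Preliminaries}


All degrees and dimensions below are at most $7$. The constants
implied by $\ll$, $\gg$ and $\asymp$ depend only on $\xi$ and on the
exponents involved. When we assume that a system such as
(\ref{sys:points}) is solvable for all large $X$, we take $c\le1$.
The assumption then also holds with $c=1$, and the implied constants
do not depend on $c$.

We identify a polynomial with its vector of coefficients and use
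freely Gel'fond's estimate $H(PQ)\asymp H(P)H(Q)$. The height $H(V)$
of a subspace $V$ of $\bR^m$ defined over $\bQ$ is the covolume of
$V\cap\bZ^m$. It is equal to the height of the orthogonal complement
of $V$ (see \cite{Sch}).

\begin{lemma}\label{lem:height}
Let $F\in\bZ[T]$ be primitive of degree at most $e$. The orthogonal
complement of $F,TF,\dots,T^{k-1}F$ in $\bR^{e+k}$ has dimension $e$
and height $\asymp H(F)^k$.
\end{lemma}

Indeed, these $k$ polynomials generate a primitive lattice by Gauss'
lemma, and multiplication by $F$ dilates all norms by a factor
$\asymp H(F)$.

\medskip
Let $\ux=(x_0,\dots,x_m)\in\bR^{m+1}$. A {\it block} of $\ux$ is a
point made of consecutive coordinates of $\ux$. The two blocks of
length $m$ are denoted $\ux^-$ and $\ux^+$, and their span is
denoted $\Pi(\ux)$. For $F=f_0+\dots+f_eT^e\in\bR[T]$ with $e<m$, we
put
$$
 F*_e\ux=\sum_{j=0}^e f_j\,(x_j,\dots,x_{j+m-e})\in\bR^{m-e+1}.
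$$
The coordinates of this point are the scalar products of $\ux$ with
$F,TF,\dots,T^{m-e}F$.

\begin{lemma}\label{lem:blocks}
Let $\xi\in\bC\setminus\bR$, and let $\ux$ and $F$ be as above.
\begin{itemize}
\item[(a)] We have $L(F*_e\ux)\ll H(F)L(\ux)$, as well as
\begin{align*}
 \|F*_e\ux\|&\ll|F(\xi)|\,\|\ux\|+H(F)L(\ux),\\
 |F(\xi)|\,\|\ux\|&\ll\|F*_e\ux\|+H(F)L(\ux).
\end{align*}
\item[(b)] A block $\uy$ of $\ux$ of length at least $2$ has
$L(\uy)\le L(\ux)$. The exterior product of $k\ge2$ such blocks of
equal length has norm $\ll\|\ux\|^2L(\ux)^{k-2}$.
\item[(c)] If $m\ge2$, $\ux\neq0$ and $L(\ux)/\|\ux\|$ is small
enough, then $\Pi(\ux)$ is a plane and, for each $\uy\in\bR^m$,
$$
 \dist(\uy,\Pi(\ux))\ll L(\uy)+\|\uy\|\,L(\ux)/\|\ux\|.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Write $\ux=\uz(a)+\ur$ with $\|\ur\|=L(\ux)$. As $\xi$ is not real,
we have $\|\uz(a)\|\asymp|a|$ in any length at least $2$. Part (a)
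follows from the identity $F*_e\uz(a)=\uz(aF(\xi))$. Part (b) holds
because the blocks of $\uz(a)$ of a given length are points
$\uz(a\xi^j)$, which lie in one plane.

For (c), note that
$s\ux^-+t\ux^+=\uz(a(s+t\xi))+s\ur^-+t\ur^+$ for $s,t\in\bR$, and
that $|a(s+t\xi)|\asymp\|\ux\|\max\{|s|,|t|\}$. Hence $\ux^-$ and
$\ux^+$ are independent. The estimate follows upon choosing $s$ and
$t$ so that $\uz(a(s+t\xi))$ is the orthogonal projection of $\uy$
on $E_{m-1}$.
\end{proof}

If $\xi$ is not real and $m\ge3$, a non-zero integral point of $E_m$
has two independent consecutive blocks of length $3$, whose vector
product is a polynomial of degree at most $2$ vanishing at $\xi$. So
$L$ has no zero on $\bZ^{m+1}\setminus\{0\}$ unless $\xi$ is
quadratic.

\medskip
We will use the following variant of the minimal points of
\cite{DS1}.

\begin{lemma}\label{lem:minimal}
Let $N$ be a norm and let $L$ be a seminorm on $\bR^m$, with
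$L\neq0$ on $\bZ^m\setminus\{0\}$. Let $c,w>0$, and suppose that the
system $N(\ux)\le X$, $L(\ux)\le cX^{-w}$ has a non-zero integral
solution for each large $X$. Then there are primitive points
$\ux_1,\ux_2,\dots$ of $\bZ^m$ such that $X_i=N(\ux_i)$ and
$L_i=L(\ux_i)$ satisfy:
\begin{itemize}
\item $X_i\le X_{i+1}$, $L_{i+1}\le L_i/2$ and $X_i\to\infty$,
\item $L(\ux)>L_i/2$ for each $\ux\in\bZ^m$ with $0<N(\ux)<X_{i+1}$,
\item $L_i\le2cX_{i+1}^{-w}$ for each large $i$.
\end{itemize}
Any two of these points are linearly independent.
\end{lemma}

\begin{proof}
Take $\ux_1\neq0$ of least norm and, recursively, take
$\ux_{i+1}\neq0$ of least norm subject to $L(\ux_{i+1})\le L_i/2$.
These points are primitive and have the first two properties. The
third one follows from the second by letting $X$ tend to $X_{i+1}$
from below. Primitive points with different values of $L$ are
independent.
\end{proof}

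The remaining lemmas concern polynomials and are needed only in
Sections 5 and 6. We put $\nu=1$ if $\xi$ is real and $\nu=2$
otherwise.

\begin{lemma}\label{lem:det}
Let $m\ge2$ and let $Q_1,\dots,Q_m\in\bR[T]$ have degree less than
$m$. If $H(Q_j)\le H_j$ and $|Q_j(\xi)|\le\epsilon H_j$ for each
$j$, then
$$
 |\det(Q_1,\dots,Q_m)|\ll\epsilon^\nu H_1\cdots H_m.
$$
\end{lemma}

To see this, use a system of coordinates which includes the value at
$\xi$ and, when $\nu=2$, the value at $\bar\xi$.

\medskip
In the next lemma, part (a) adapts an argument of \cite{DS2} and
\cite{BS}, while part (b) goes back to \cite{DS1} (see also \S3 of
\cite{Poe}).

\begin{lemma}\label{lem:poly}
Let $n\ge2$, $0<c\le1$ and $w>1$ with $\nu(w+1)>2n-1$. Suppose that
$[\bQ(\xi):\bQ]>n$ and that, for each large $X$, there is a non-zero
$P\in\bZ[T]$ with
\begin{equation}\label{sys:poly}
 \deg(P)\le n,\qquad H(P)\le X,\qquad|P(\xi)|\le cX^{-w}.
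\end{equation}
Let $(P_i)_{i\ge1}$ be given by Lemma \ref{lem:minimal}, with
$X_i=H(P_i)$ and $L_i=|P_i(\xi)|$.
\begin{itemize}
\item[(a)] For large $i$, the polynomial $P_i$ is irreducible of
degree $n$, and
$$
 1\ll(X_iX_{i+1})^n(L_i/X_i)^\nu.
$$
\item[(b)] If $P_i,\dots,P_j$ span a plane, then
$$
 X_{i+1}L_i\asymp X_jL_{j-1}
 \quad\text{and}\quad
 \|P_i\wedge P_{i+1}\|\asymp\|P_{j-1}\wedge P_j\|.
$$
The set $I$ of indices $i$ for which $P_{i-1},P_i,P_{i+1}$ are
linearly independent is infinite.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $F\in\bZ[T]$ be irreducible, with $1\le\deg(F)<n$ and large
height $H$. If $X$ is a small constant multiple of $H$, a solution
$P$ of (\ref{sys:poly}) is not divisible by $F$. Lemma
\ref{lem:det}, applied to their resultant, gives
$$
 1\ll H^{2n-1}\max\{|F(\xi)|/H,\ H^{-w-1}\}^\nu,
$$
and so $|F(\xi)|\gg H^{1-(2n-1)/\nu}$. This bound extends by
multiplicativity to all non-zero integral polynomials of degree at
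most $n$ without an irreducible factor of degree $n$. It is violated
by $P_i$ for large $i$. Thus $P_i$ and $P_{i+1}$ are irreducible of
degree $n$ and coprime, and their resultant yields the inequality.

(b) No non-zero integral polynomial has the form $sP_i+tP_{i+1}$
with $|s|,|t|\le1/4$, by Lemma \ref{lem:minimal}. By Minkowski's
theorem, $\bZ P_i+\bZ P_{i+1}$ therefore has index less than $16$ in
the group of integral points of its span. The two estimates follow,
because $P_i\wedge P_{i+1}$ and $P_i(\xi)P_{i+1}-P_{i+1}(\xi)P_i$
are alternating bilinear functions of the pair, and the second one
has height $\asymp X_{i+1}L_i$. Since $X_jL_{j-1}\to0$, the sequence
cannot remain in a plane.
\end{proof}

\begin{lemma}\label{lem:form}
Let $P,Q,R\in\bZ[T]$ be linearly independent of degree $n\ge2$, with
$Q$ and $R$ coprime. Then
$$
 \varphi(F)=\det(FP,\ Q,\dots,T^{n-2}Q,\ R,\dots,T^{n-2}R)
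$$
is a non-zero linear form with integer coefficients on the
polynomials $F$ of degree at most $n-2$. It vanishes at $F$ if and
only if $FP=BQ+CR$ for some $B$ and $C$ of degree at most $n-2$.
\end{lemma}

\begin{proof}
The last $2n-2$ polynomials are independent, which gives the second
assertion. If $\varphi=0$, write $T^jP=B_jQ+C_jR$ in this way for
$0\le j\le n-2$. For $j<n-2$, the polynomial $TB_j-B_{j+1}$ is
divisible by $R$ and has degree less than $n$, so it is zero. Then
$B_{n-2}=T^{n-2}B_0$ and $B_0$ is constant. So is $C_0$, against the
independence of $P,Q,R$.
\end{proof}


\section{Proof of Theorem \ref{thm:points}}


Let $0<c\le1$ and suppose that (\ref{sys:points}) has a non-zero
integral solution for each large $X$. We have to show that $c\gg1$.
Let $(\ux_i)_{i\ge1}$ be given by Lemma \ref{lem:minimal} for the
Euclidean norm. We consider only large indices $i$, so that
\begin{equation}\label{Li}
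 L_i\le2cX_{i+1}^{-\lambda}
\end{equation}
and so that $\Pi_i=\Pi(\ux_i)$ is a plane of $\bR^n$. Put
$$
 \delta_i=X_{i+1}L_i/X_i.
$$

\begin{lemma}\label{lem:basis}
For infinitely many $i$, there are indices
$i\le k_1\le\dots\le k_{n-3}$, no three of the $k_j$ being equal,
such that
$$
 1\ll X_i^2L_{i-1}\,\delta_{k_1}\cdots\delta_{k_{n-3}}.
$$
\end{lemma}

\begin{proof}
For any $i$, the planes $\Pi_k$ with $k\ge i$ span $\bR^n$.
Otherwise, some non-zero $F\in\bZ[T]$ of degree less than $n$ would
satisfy $F*_{n-1}\ux_k=0$ for all $k\ge i$. Lemma \ref{lem:blocks}
(a) would give $|F(\xi)|\ll H(F)L_k/X_k$ for these $k$, and so
$F(\xi)=0$, which is excluded.

In particular, we have $\Pi_{i-1}\neq\Pi_i$ for infinitely many $i$.
For such an index, we build a basis of $\bR^n$ as follows. We begin
with $\ux_i^-$, $\ux_i^+$ and one of the points $\ux_{i-1}^\pm$
which is not in $\Pi_i$. We then go through
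$\ux_{i+1}^-,\ux_{i+1}^+,\ux_{i+2}^-,\ux_{i+2}^+,\dots$ in this
order, and keep each point which is not in the span of those already
chosen. Let the last $n-3$ points of the basis come from
$\ux_{k_1+1},\dots,\ux_{k_{n-3}+1}$. No index occurs more than
twice.

The determinant of this basis is a non-zero integer. Its absolute
value is the product of the distances from each point to the span of
the preceding ones. The first two points contribute at most $X_i^2$.
By Lemma \ref{lem:blocks}, the third one contributes
$\ll L_{i-1}+X_{i-1}L_i/X_i\ll L_{i-1}$. Finally, when a block of
$\ux_{k+1}$ is chosen, the span of the preceding points already
contains $\Pi_k$. This block thus contributes
$\ll L_{k+1}+X_{k+1}L_k/X_k\ll\delta_k$.
\end{proof}

For $n=4$, the estimate (\ref{Li}) gives $L_{i-1}\le2c/X_i$ and
$\delta_{k_1}\le2c/X_i$. Lemma \ref{lem:basis} then shows that
$c^2\gg1$, and this case is settled.

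From now on, let $n=6$ and $\lambda=1/\gamma$. The next two lemmas
control the growth of the sequence $(X_i)_{i\ge1}$.

\begin{lemma}\label{lem:quadratic}
Each non-zero $G\in\bZ[T]$ of degree at most $2$ satisfies
$|G(\xi)|\gg H(G)^{-\gamma}$. Moreover, for large $i$, the three
blocks of $\ux_i$ of length $5$ are linearly independent.
\end{lemma}

\begin{proof}
We may assume that $G$ is primitive. Let $\ux\in\bZ^7$ be non-zero,
with $L(\ux)$ small enough for $\Pi(\ux)$ to be a plane. If
$G*_2\ux=0$, this plane is the orthogonal complement of
$G,TG,T^2G,T^3G$ in $\bR^6$, and its height is at most $\|\ux\|^2$.
By Lemma \ref{lem:height}, we thus have
\begin{equation}\label{kill}
 G*_2\ux=0\quad\Longrightarrow\quad H(G)^2\ll\|\ux\|.
\end{equation}

Let $M$ be a large constant. For the first assertion, we may assume
that $H(G)$ is large in terms of $M$. Take a solution $\ux$ of
(\ref{sys:points}) with $X=(MH(G))^\gamma$. Since $\gamma<2$, it
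follows from (\ref{kill}) that $G*_2\ux\neq0$. Hence
$$
 1\le\|G*_2\ux\|\ll|G(\xi)|(MH(G))^\gamma+M^{-1},
$$
which gives the lower bound for $|G(\xi)|$.

A relation among the three blocks of $\ux_i$ means that
$G*_2\ux_i=0$ for some primitive $G$. Then
$$
 H(G)^{-\gamma}\ll|G(\xi)|\ll H(G)L_i/X_i\ll H(G)X_i^{-\gamma},
$$
so that $X_i\ll H(G)^\gamma$. With (\ref{kill}), this gives
$X_i\ll X_i^{\gamma/2}$, and $i$ is bounded.
\end{proof}

\begin{lemma}\label{lem:growth}
We have $X_iL_i\gg1$ for each large $i$.
\end{lemma}

\begin{proof}
Put $\theta=X_iL_i$. By Lemma \ref{lem:blocks} (b), the determinant
of the four blocks of $\ux_i$ of length $4$ is $\ll\theta^2$. We may
therefore assume that it vanishes. Then $F*_3\ux_i=0$ for some
primitive $F\in\bZ[T]$ of degree at most $3$. Since $F(\xi)\neq0$,
this relation cannot hold for all later points. So there is an index
$j\ge i$ with
$$
 F*_3\ux_j=0
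 \quad\text{and}\quad
 \uy:=F*_3\ux_{j+1}\in\bZ^4\setminus\{0\}.
$$

For $k=i$ and for $k=j$, Lemma \ref{lem:quadratic} shows that the
blocks of $\ux_k$ of length $5$ span the orthogonal complement of
$F$ and $TF$ in $\bR^5$. By Lemmas \ref{lem:height} and
\ref{lem:blocks} (b), we get $H(F)^2\ll X_k^2L_k$. These two
estimates give respectively
$$
 H(F)\ll\theta L_i^{-1/2}\le\theta L_j^{-1/2}
 \quad\text{and}\quad
 |F(\xi)|\ll H(F)L_j/X_j\ll L_j^{3/2}.
$$
We also have $X_{j+1}\ll L_j^{-\gamma}$ by (\ref{Li}). Assuming as
we may that $\theta\le1$, we deduce from Lemma \ref{lem:blocks} (a)
that
\begin{equation}\label{y}
 \|\uy\|\ll L_j^{3/2-\gamma}
 \quad\text{and}\quad
 L(\uy)\ll\theta L_j^{1/2}.
\end{equation}

As $L(\uy)$ is small, the points $\uy^-$ and $\uy^+$ of $\bZ^3$ are
independent. Their vector product is a non-zero $G\in\bZ[T]$ of
degree at most $2$ with $G*_2\uy=0$ and $H(G)\le\|\uy\|^2$. Lemmas
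\ref{lem:quadratic} and \ref{lem:blocks} (a) now give
$$
 1\ll H(G)^\gamma|G(\xi)|
  \ll H(G)^{\gamma+1}L(\uy)/\|\uy\|
  \le\|\uy\|^{2\gamma+1}L(\uy).
$$
Since $(\gamma-3/2)(2\gamma+1)=1/2$, the last quantity is
$\ll\theta$ by (\ref{y}).
\end{proof}

Lemma \ref{lem:growth} and (\ref{Li}) imply $X_{k+1}\ll X_k^\gamma$.
As $1-1/\gamma=1/\gamma^2$, it follows that
$$
 \delta_k\ll X_{k+1}^{1/\gamma^2}X_k^{-1}\ll X_k^{-1/\gamma^2}
$$
for each large $k$. In Lemma \ref{lem:basis} we have
$k_1+1\le k_3$, and so
$$
 \delta_{k_1}\delta_{k_3}
 \ll X_{k_1+1}^{1/\gamma^2}X_{k_1}^{-1}X_{k_3}^{-1/\gamma^2}
 \le X_i^{-1}
 \quad\text{and}\quad
 \delta_{k_2}\ll X_i^{-1/\gamma^2}.
$$
That lemma therefore yields
$$
 1\ll X_i^2\cdot cX_i^{-1/\gamma}\cdot X_i^{-1}
      \cdot X_i^{-1/\gamma^2}=c,
$$
which completes the proof.


\section{Proof of Theorem \ref{thm:integers}}


Put $n=d-1$ and let $\lambda$ and $c$ be as in Theorem
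\ref{thm:points}, so that $\tau=1+1/\lambda$. We follow the
construction of \cite{DS2}, and use Eisenstein's criterion as in
\cite{BT} to prescribe the degree.

Let $X$ be a large number for which the convex body $\cC$ defined by
(\ref{sys:points}) has no non-zero integral point, and put
$Y=X^\lambda$. By Mahler's duality theorem, the last minimum of the
polar body of $\cC$ is $\ll1$. A bounded dilation of that body
therefore contains a basis $Q_0,\dots,Q_n$ of the group of integral
polynomials of degree at most $n$ (see Chapters V and VIII of
\cite{Cas}). Now $\cC$ contains the ball of radius $c/Y$ and the
disk of radius $X$ in $E_n$, while the scalar product of $\uz(a)$
and $Q_k$ is $\re(aQ_k(\xi))$. Consequently,
$$
 H(Q_k)\ll Y
 \quad\text{and}\quad
 |Q_k(\xi)|\ll X^{-1}
 \qquad(0\le k\le n).
$$

For a constant $M>0$, write
$$
 R=(T-\xi)(T-\bar\xi)(T^{n-1}+MY)=T^d+2+\sum_{k=0}^n\theta_kQ_k
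$$
with $\theta_k\in\bR$. Choose $a_k\in4\bZ$ with
$|a_k-\theta_k|\le2$. The polynomial $P=T^d+2+\sum a_kQ_k$ is monic
and irreducible, and it satisfies $H(P-R)\ll Y$ and
$|P(\xi)|\ll X^{-1}$ independently of $M$. As
$R'(\xi)=(\xi-\bar\xi)(\xi^{n-1}+MY)$, we can fix $M$ so that
$|P'(\xi)|\ge Y$. Then $H(P)\asymp Y$, and the root $\alpha$ of $P$
which is closest to $\xi$ satisfies
$$
 |\xi-\alpha|\le d\,\frac{|P(\xi)|}{|P'(\xi)|}
 \ll\frac1{XY}\ll H(\alpha)^{-\tau}.
$$
As $X$ grows, we obtain infinitely many algebraic integers of degree
$d$, of which at most one is equal to $\xi$. This proves the first
assertion.

\medskip
For the second one we use purely imaginary numbers, for which the
even and the odd parts of a polynomial behave independently (compare
with the exceptional algebraic numbers of \cite{BE}). Write $d=2m+1$.
Suppose that $\eta>0$ and $\kappa>0$ satisfy
\begin{equation}\label{monic}
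 |B(\eta)|\gg H(B)^{-\kappa}
 \quad\text{for each monic $B\in\bZ[T]$ of degree $m$,}
\end{equation}
and put $\xi=\sqrt{-\eta}$. Let $\alpha$ be an algebraic integer of
degree at most $d$ with $|\xi-\alpha|\le1$. Multiplying its minimal
polynomial by a power of $T$, we get a monic polynomial of degree
$d$ and height $H(\alpha)$, which we write as
$$
 P(T)=A(-T^2)+(-1)^mTB(-T^2)
$$
with $A,B\in\bZ[T]$ and $B$ monic of degree $m$. The imaginary part
of $P(\xi)$ is $\pm\sqrt\eta\,B(\eta)$, while
$|P(\xi)|\ll H(\alpha)|\xi-\alpha|$. Thus (\ref{monic}) implies
$$
 |\xi-\alpha|\gg H(\alpha)^{-\kappa-1}.
$$

Let $d=5$. The number $\eta=1/\sqrt2$ satisfies (\ref{monic}) with
$\kappa=1$, because $2B(\eta)$ is a non-zero element of
$\bZ[\sqrt2]$. The corresponding $\xi$ has degree $4$, so only the
constant can be improved in the theorem. Moreover, for $\kappa>1$
and for a large integer $|a|$, the set of $\eta\in[1,2]$ for which
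$\eta^2+a\eta$ is within $|a|^{-\kappa}$ of an integer has measure
$O(|a|^{-\kappa})$. By the Borel--Cantelli lemma, (\ref{monic}) holds
for almost all $\eta\in[1,2]$, and so for some transcendental
$\eta$.

Let $d=7$. Roy's work (Propositions 2.1 and 3.2 and Section 4 of
\cite{Roy2}) provides a transcendental number $\eta>0$ and points
$(y_{k,0},y_{k,1},y_{k,2})\in\bZ^3$, of norm $Y_k\to\infty$, such
that
$$
 Y_{k+1}\asymp Y_k^\gamma,\qquad
 \max_{j=1,2}|y_{k,0}\eta^j-y_{k,j}|\ll Y_k^{-1},\qquad
 \dist(y_{k,0}\eta^3,\bZ)\gg1.
$$
We argue as in Section 9 of \cite{Roy1}. For a monic cubic $B$, the
number $y_{k,0}B(\eta)$ is congruent modulo $\bZ$ to
$y_{k,0}\eta^3+O(H(B)/Y_k)$. Choose the least $k$ for which $Y_k$
exceeds a suitable constant multiple of $H(B)$. Then
$|y_{k,0}B(\eta)|\gg1$ and $Y_k\ll H(B)^\gamma$. So (\ref{monic})
holds with $\kappa=\gamma$, and $\kappa+1=\gamma^2$ as required.


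\section{Proof of Theorem \ref{thm:four}}


Let $0<c\le1$ and suppose that (\ref{sys:poly}) is solvable for each
large $X$, with $n=4$ and $w=\gamma^2$. We show again that $c\gg1$.
Lemma \ref{lem:poly} applies since $2(\gamma^2+1)>7$. Fix a large
$i\in I$ and put $(P,Q,R)=(P_{i-1},P_i,P_{i+1})$.

We claim that $P,TP,Q,TQ,R,TR$ are linearly independent. If not,
since $Q$ and $R$ are coprime, there is a relation $AP=BQ+CR$ with
$A,B,C$ of degree at most $1$ and with $A=a_0+a_1T\in\bZ[T]$
primitive. The form $\varphi$ of Lemma \ref{lem:form} then vanishes
at $A$ and at $TA$, and so
$$
 \varphi(f_0+f_1T+f_2T^2)=N(f_0a_1^2-f_1a_0a_1+f_2a_0^2)
$$
for a non-zero integer $N$. Its value at $F=(T-\xi)(T-\bar\xi)$ is
$N|A(\xi)|^2$, and $|A(\xi)|\gg1$ because $\xi$ is not real. On the
other hand $FP$ vanishes at $\xi$, so Lemma \ref{lem:det} gives
$$
 1\ll|\varphi(F)|\ll X_{i-1}X_i^3X_{i+1}^3(L_i/X_i)^2
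  \ll X_{i+1}^{5-2\gamma^2}.
$$
As $2\gamma^2>5$, this is impossible for large $i$, and the claim
follows.

Lemma \ref{lem:det}, applied to these six polynomials, and Lemma
\ref{lem:poly} (a) give, after taking square roots,
$$
 1\ll X_iX_{i+1}L_{i-1}\ll cX_i^{-\gamma}X_{i+1}
 \quad\text{and}\quad
 1\ll X_iX_{i+1}^2L_i\ll cX_iX_{i+1}^{-1/\gamma}.
$$
Multiplying the first estimate by the $\gamma$-th power of the
second, we obtain $c^{1+\gamma}\gg1$.

Finally, by Theorem 1.2 of \cite{Roy1}, there is a transcendental
$\eta>0$ such that, for each large $X$, some non-zero $Q\in\bZ[T]$ of
degree at most $2$ and height at most $X$ has
$|Q(\eta)|\ll X^{-\gamma^2}$. The number $\xi=\sqrt{-\eta}$ and the
polynomials $Q(-T^2)$ prove the last assertion of the theorem.


\section{Proof of Theorem \ref{thm:three}}


Suppose that $[\bQ(\xi):\bQ]>3$. Lemma \ref{lem:poly} applies with
$n=3$, since $w>4.17$. Let $i_1<i_2<\cdots$ be the elements of $I$
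and, for $i=i_k$, put
$$
 y_k=\log X_i,\qquad z_k=\log X_{i+1},\qquad
 d_k=-\log(X_{i+1}L_i).
$$
Below, $k$ is large and $a\lesssim b$ means $a\le b+O(1)$. The
polynomials $P_j$ with $i_k\le j\le i_{k+1}$ span a plane. So we have
$y_k\le z_k\le y_{k+1}$ and, by Lemma \ref{lem:poly},
\begin{equation}\label{dk}
 (w-1)y_{k+1}\lesssim d_k\lesssim2(y_k+z_k).
\end{equation}

For $i=i_k$, put $(P,Q,R)=(P_{i-1},P_i,P_{i+1})$, and let
$\tilde P=P-tQ$ be the component of $P$ orthogonal to $Q$. Then
$|t|\ll1$, and Lemma \ref{lem:poly} (b) gives
$$
 \log H(\tilde P)\lesssim p_k:=y_{k-1}+z_{k-1}-y_k,
 \qquad
 \log|\tilde P(\xi)|\lesssim-d_{k-1}-y_k.
$$
None of the determinants below changes when $P$ is replaced by
$\tilde P$. To estimate them with Lemma \ref{lem:det}, note that
$$
 \exp(-d_{k-1}-y_k-p_k)=L_{i_{k-1}}/X_{i_{k-1}}
 \ge L_i/X_i=\exp(-d_k-y_k-z_k).
$$

By Lemma \ref{lem:form}, one of the two integers
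$\det(T^jR,P,TP,Q,TQ)$ with $j=0,1$ is not zero. This gives
$d_{k-1}\lesssim y_{k-1}+z_{k-1}+z_k$, and so
\begin{equation}\label{zk}
 (w-2)y_k-y_{k-1}\lesssim z_k.
\end{equation}
Hence $r=\liminf z_k/y_k\ge1$ satisfies $r+1/r\ge w-2>13/6$. It
follows that $z_k\ge(3/2)y_k$ for large $k$.

With $\varphi$ as in Lemma \ref{lem:form}, put
$A_k=\varphi(T)-\varphi(1)T$. This is a non-zero polynomial of
$\bZ[T]$ with $\varphi(A_k)=0$ and $A_k(\xi)=\varphi(T-\xi)$. By
Lemma \ref{lem:det},
\begin{align*}
 \log H(A_k)&\lesssim t_k:=y_k+2z_k-d_{k-1},\\
 \log|A_k(\xi)|&\lesssim s_k:=y_{k-1}+z_{k-1}+z_k-d_k.
\end{align*}
Write $y'=y_{k-1}$, $y=y_k$ and $z=z_k$. From (\ref{dk}) and
(\ref{zk}) we have
\begin{gather*}
 3.17y\lesssim d_{k-1},\qquad 3.17z\lesssim d_k,\qquad
 2.17y-y'\lesssim z,\qquad y'\le2y/3,\\
 p_k\le y',\qquad t_{k-1}\lesssim2y-2.17y',\qquad
 s_k\lesssim y'+y-2.17z.
\end{gather*}

We claim that $A_{k-1}$ and $A_k$ are linearly independent.
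Otherwise both are integer multiples of one primitive polynomial $U$,
which thus has $\log H(U)\lesssim t_{k-1}$ and
$\log|U(\xi)|\lesssim s_k$. As $\varphi(U)=0$, we can write
$UP=BQ+CR$ with $B$ and $C$ of degree at most $1$, and $C\neq0$
because $P$ and $Q$ are coprime. So the polynomials
$Q,TQ,T^2Q,UP,TUP$, together with one of $R,TR,T^2R$, have a non-zero
determinant. By Lemma \ref{lem:det}, the larger of the numbers
$$
 2y+2p_k+2t_{k-1}-d_k
 \quad\text{and}\quad
 2y+z+p_k+t_{k-1}+s_k-d_{k-1}
$$
is then bounded from below. However, up to $O(1)$, they are
respectively at most
\begin{align*}
 6y-2.34y'-3.17z&\lesssim0.83y'-0.87y\le-0.3y,\\
 1.83y-0.17y'-1.17z&\lesssim y'-0.7y\le-0.03y.
\end{align*}
This contradiction proves the claim.

The determinant of $A_{k-1}$ and $A_k$ is therefore a non-zero
integer, which gives
$0\lesssim\max\{t_{k-1}+s_k,\ t_k+s_{k-1}\}$. Here
$t_{k-1}+s_k\lesssim3y-2.17z\le-y/4$. So we must have
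$0\lesssim t_k+s_{k-1}$ and, by (\ref{dk}), this implies
$$
 2(w-2)y_k\lesssim2y_{k+1}+y_{k-1}+y_{k-2}.
$$
The number $\rho=\liminf y_{k+1}/y_k$ thus satisfies
$$
 2(w-2)\le2\rho+\rho^{-1}+\rho^{-2}.
$$
We know that $\rho\ge3/2$, while (\ref{dk}) gives
$\rho\le2/(w-3)<1+1/\sqrt2$. On this interval the right hand side is
increasing, and its value at $1+1/\sqrt2$ is $10-4\sqrt2$. We
conclude that $w<7-2\sqrt2$, contrary to the hypothesis.


\end{document}
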